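\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}
\newcommand\supp{\operatorname{supp}}

\begin{document}

\title{On sets defining few distances from each point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Szemer\'edi showed that among $n$ points in the plane, no three on a line, some point determines at least $(n-1)/3$ distinct distances to the others. We prove that for large $n$ some point determines at least $(\frac13+c)n$ distances, where $c>0$ is an absolute constant, and that this even holds on average. This answers a question of Erd\H{o}s and Pach. The same bound holds for sets with no four points on a line or circle, and there is an analogue in every higher dimension. These results follow from a stability theorem, according to which no large set comes close to equality in Szemer\'edi's double count.
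\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a finite set $P$ in Euclidean space and a point $a\in P$, write $D(a)$ for the number of distinct distances from $a$ to the other points of $P$. The following theorem of Szemer\'edi was published by Erd\H{o}s \cite{erdos75} in 1975.

\begin{theorem}[Szemer\'edi]\label{szem}
Let $P$ be a set of $n$ points in the plane, no three on a line. Then $D(a)\geq (n-1)/3$ for some $a\in P$.
\end{theorem}

The proof, which we give in Section \ref{szem-sec}, counts isosceles triangles in two ways. Szemer\'edi conjectured that such a set determines at least $\lfloor n/2\rfloor$ distances in all, as the vertices of a regular polygon do. For points in convex position this is a theorem of Altman \cite{altman}. Also in convex position, Dumitrescu \cite{dumitrescu} raised the constant in Theorem \ref{szem} to $13/36$, and Nivasch, Pach, Pinchasi and Zerbib \cite{nppz} raised it a little further.

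Without convexity the constant $1/3$ has, as far as we know, never been improved, even for the total number of distances. The latest result is that of \'Agoston and Bhowmick \cite{ab}, who obtain $\lfloor n/3\rfloor+1$ distances in total for $n\geq 4$ by examining the diameters of $P$. For arbitrary planar sets, Guth and Katz \cite{gk} obtain a constant times $n/\log n$ distances in total, and it has recently been shown \cite{openai} that almost every point determines $n^{1-\eps}$ distances. These bounds are sublinear, so they do not bear on the constant.

Erd\H{o}s \cite{erdos87} and Erd\H{o}s and Pach \cite{erdos-pach} asked whether $1/3$ can be increased in Theorem \ref{szem} if one assumes in addition that no four points lie on a circle; see also \cite[Problems 654 and 1082]{bloom}. Our main result is that it can, and that the additional assumption is not needed.

\begin{theorem}[Erd\H{o}s--Pach problem]\label{main}
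There are absolute constants $c>0$ and $n_0$ with the following property. If $P$ is a set of $n\geq n_0$ points in the plane, no three on a line, then
\[ \frac1n\sum_{a\in P}D(a)\geq \Big(\frac13+c\Big)n. \]
In particular some point of $P$ determines at least $(\frac13+c)n$ distances.
\end{theorem}

One may instead keep the assumption on circles and weaken the one on lines.

\begin{theorem}\label{main-circles}
The conclusion of Theorem \ref{main} also holds for sets of $n\geq n_0$ points in the plane in which no two pairs have the same perpendicular bisector. In particular it holds if no four points lie on a line or on a circle.
\end{theorem}

In $\R^d$, Szemer\'edi's argument gives the constant $1/(d+1)$ when no $d+1$ points lie on a hyperplane. This too can be improved.

\begin{theorem}[Higher dimensions]\label{main-d}
For every $d\geq 2$ there are $c_d>0$ and $n_0(d)$ with the following property. If $P$ is a set of $n\geq n_0(d)$ points in $\R^d$, no $d+1$ on a hyperplane, then
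\[ \frac1n\sum_{a\in P}D(a)\geq \Big(\frac1{d+1}+c_d\Big)n. \]
\end{theorem}

Our proof uses compactness and gives no value for $c$. It does not prove Szemer\'edi's conjecture. Nor does it cover the variant of the Erd\H{o}s--Pach question in which concyclic quadruples are excluded but collinear points are unrestricted.

All three theorems rest on a statement about arbitrary finite sets. Fix $d\geq 2$ and write
\[ k:=d+1 \]
throughout the paper. The reader who is interested only in the plane may take $d=2$ and $k=3$, and read ``circle'' for ``sphere''. For $a\in P$, a \emph{shell about $a$} is a nonempty set of the form $\{p\in P:|p-a|=r\}$ with $r>0$, so there are $D(a)$ shells about $a$. For $p\neq a$, let $m(a,p)$ be the size of the shell about $a$ that contains $p$. For distinct $p,q\in P$, let
\[ w(p,q):=|\{a\in P:|a-p|=|a-q|\}| \]
be the number of points of $P$ on their perpendicular bisector. The \emph{defect} of $P$ is
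\[ \Delta(P):=\sum_{a\neq p}|m(a,p)-k|+\sum_{p\neq q}|w(p,q)-d|. \]
Sums of this kind always run over ordered pairs of points of $P$. In the plane, defect zero would mean that every shell is a triple and that every bisector contains exactly two points.

\begin{theorem}[Stability theorem]\label{stability}
For every $d\geq 2$ there are $\delta>0$ and $n_1$ such that every set $P$ of $n\geq n_1$ points in $\R^d$ has $\Delta(P)\geq\delta n^2$.
\end{theorem}

\emph{Proof methods.} We use the general principle that a nearly extremal count forces rigid structure, as in the work of Green and Tao \cite{green-tao} on ordinary lines. They start from an identity behind Melchior's inequality and keep the error terms that are usually discarded. When these terms are small, the configuration is combinatorially perfect almost everywhere. This forces the points onto a curve of low degree, where the problem can be finished directly. Our treatment of Szemer\'edi's inequality has a similar outline. The perfect object is now a block design rather than a triangular grid, and the curve is a circle rather than a cubic. The mechanism that produces the curve is different. Green and Tao apply Chasles's theorem to small hexagons, whereas we use the spectrum of the design.

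In outline, suppose that $P$ is planar and has defect $o(n^2)$. Choose $a\in P$ at random, and average a bounded function of mean zero over each shell about $a$. The design property implies that, in expectation, only one third of the variance survives. The computation is the familiar one with the Gram matrix of a design, as in Bose's proof \cite{bose} of Fisher's inequality.

On the other hand, consider the span of $x$, $y$ and $x^2+y^2$ modulo constants. It has dimension at most three. For each $a$ it contains the squared distance from $a$, which the averaging leaves unchanged. So \emph{at least} one third of the variance survives on this space, in the sense of traces.

Since the two bounds agree, all the shell averages must be linear in the squared radius. Linear regression is known to be a restrictive property; compare Eaton's characterisation \cite{eaton} of spherical distributions. Here a short argument with the circle of best fit shows that, in the limit, the points lie on that circle. But on a circle our space has dimension at most two, so at least half of the variance survives. This is a contradiction.

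\section{Examples and near-counterexamples}\label{examples-sec}

The examples in this section are not used in the proofs. They indicate which properties of Euclidean space a proof has to use.\vspace{11pt}

\emph{Regular polygons.} Every vertex of a regular $n$-gon has $D(a)=\lfloor n/2\rfloor$, so the constant $c$ in Theorem \ref{main} is at most $1/6$. For odd $n$ we have $m(a,p)=2$ and $w(p,q)=1$ for all pairs, and the defect is $2n(n-1)$.\vspace{11pt}

\emph{Finite fields.} There is no purely combinatorial obstacle to equality in Theorem \ref{szem}. Let $n$ be a power of $4$. The field $\F_n$ has $(n-1)/3$ nonzero cubes, to which we assign distinct real numbers in $[1,2]$. Declare the distance between distinct $p,q\in\F_n$ to be the number assigned to $(p-q)^3$. This defines a metric, since the characteristic is $2$, and all of its shells have size three. A point $a$ is equidistant from $p$ and $q$ exactly when $p-a=\omega(q-a)$ for one of the two primitive cube roots of unity $\omega$. Hence every bisector contains exactly two points, and every point determines exactly $(n-1)/3$ distances. The case $n=4$ is a regular tetrahedron.\vspace{11pt}

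\emph{The round sphere.} A more serious near-counterexample is the uniform measure on $S^2$. Averaging over the circles centred at $a\in S^2$ projects the $(2l+1)$-dimensional space of spherical harmonics of degree $l$ onto a line. If $a$ is uniformly random, then by rotational symmetry a proportion $1/(2l+1)$ of the variance survives. This is at most $1/3$ for all $l\geq1$. Thus the sphere passes the test described in the introduction, with equality on linear functions. Our argument must therefore distinguish the plane from the sphere. It does so in Proposition \ref{on-sphere}, using the fact that the functions $|x-a|^2$ all have the same quadratic part.

\section{Szemer\'edi's proof of the \texorpdfstring{$n/3$}{n/3} bound}\label{szem-sec}

We present Szemer\'edi's argument in a form that retains its error terms. Let $P$ be any set of $n$ points in $\R^d$. Count the ordered triples $(a,p,q)$ of distinct points with $|a-p|=|a-q|$, first by $(a,p)$ and then by $(p,q)$. This gives $\sum_{a\neq p}(m(a,p)-1)=\sum_{p\neq q}w(p,q)$, or equivalently
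\begin{equation}\label{double-count}
\sum_{a\neq p}(m(a,p)-k)=\sum_{p\neq q}(w(p,q)-d).
\end{equation}
Next, $D(a)=\sum_{p\in P\setminus\{a\}}1/m(a,p)$, and for every $m>0$ we have
\[ \frac1m=\frac1k-\frac{m-k}{k^2}+\frac{(m-k)^2}{k^2m}. \]
Summing over all pairs and using \eqref{double-count}, we obtain the identity
\begin{equation}\label{identity}
\begin{split}
\sum_{a\in P}D(a)=\frac{n(n-1)}{k}&+\frac1{k^2}\sum_{p\neq q}(d-w(p,q))\\
&+\frac1{k^2}\sum_{a\neq p}\frac{(m(a,p)-k)^2}{m(a,p)}.
\end{split}
\end{equation}
If no $d+1$ points lie on a hyperplane, then $w(p,q)\leq d$ and both sums on the right are non-negative. Dropping them proves Theorem \ref{szem}. Keeping them gives the following.

\begin{proposition}[Few distances imply small defect]\label{small-defect}
Let $P$ be a set of $n$ points in $\R^d$. Suppose either that no $d+1$ points of $P$ lie on a hyperplane, or that $d=2$ and no two pairs of points of $P$ have the same perpendicular bisector. Then
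\[ \sum_{a\in P}D(a)\geq\frac{n(n-1)}{k}+\frac{\Delta(P)}{k^2(k+1)}. \]
\end{proposition}

\begin{proof}
For a positive integer $m\neq k$ we have $|m-k|/m\geq 1/(k+1)$. So $(m-k)^2/m\geq|m-k|/(k+1)$ for every positive integer $m$. By \eqref{identity}, it remains to show that
\begin{equation}\label{w-bound}
\sum_{p\neq q}(d-w(p,q))\geq\frac1{k+1}\sum_{p\neq q}|w(p,q)-d|.
\end{equation}
Under the first hypothesis this is clear, since $w(p,q)\leq d$.

Under the second hypothesis, the line through two distinct points $a,a'\in P$ is the bisector of at most two ordered pairs $(p,q)$. Counting quadruples $(a,a',p,q)$ therefore gives
\[ \sum_{p\neq q}w(p,q)(w(p,q)-1)\leq 2n(n-1). \]
Since $(w-2)^2=w(w-1)-2+3(2-w)$ and $w$ is an integer, it follows that
\[ \sum_{p\neq q}|w(p,q)-2|\leq\sum_{p\neq q}(w(p,q)-2)^2\leq3\sum_{p\neq q}(2-w(p,q)). \]
This implies \eqref{w-bound}.
\end{proof}

\section{Almost perfect shells and mixing}\label{mixing-sec}

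The next lemma is the only place where we use the smallness of the defect. It limits how well a function of $p$ can be predicted from the distance between $p$ and a random point of $P$.

\begin{lemma}[Mixing inequality]\label{mixing}
Let $P$ be a set of $n$ points in $\R^d$. Let $a,p$ be independent uniformly random points of $P$, and put $r:=|a-p|$. Suppose that $g:P\to\R$ and $h:P\times[0,\infty)\to\R$ are bounded in absolute value by $M$. Then
\begin{equation}\label{mixing-eq}
\begin{split}
\E\big(2g(p)h(a,r)-h(a,r)^2\big)\leq\frac1k\E\big(g(p)^2\big)&+\frac dk\big(\E g(p)\big)^2\\
&+M^2\frac{\Delta(P)+n}{n^2}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We bound the sum of $2g(p)h(a,r)-h(a,r)^2$ over all $n^2$ pairs $(a,p)$. Each of the $n$ terms with $a=p$ is at most $g(p)^2\leq M^2$.

Group the remaining terms into shells. If $S$ is a shell about $a$, then $h(a,r)$ takes a single value $h_S$ on $S$. Put $g(S):=\sum_{p\in S}g(p)$. Since $2h_Sg(S)-kh_S^2\leq g(S)^2/k$, the contribution of $S$ is
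\[ 2h_Sg(S)-|S|h_S^2\leq\frac1k\,g(S)^2+M^2\big||S|-k\big|. \]
Summing over $a$ and over the shells $S$ about $a$, we have
\[ \sum_{a,S}\big||S|-k\big|\leq\sum_{a\neq p}|m(a,p)-k|. \]
Each point lies in $n-1$ of these shells, and two distinct points $p,q$ lie together in $w(p,q)$ of them. Hence
\begin{align*}
\sum_{a,S}g(S)^2&=(n-1)\sum_p g(p)^2+\sum_{p\neq q}w(p,q)g(p)g(q)\\
&\leq n\sum_pg(p)^2+d\Big(\sum_pg(p)\Big)^2+M^2\sum_{p\neq q}|w(p,q)-d|.
\end{align*}
Combining these bounds and dividing by $n^2$ gives \eqref{mixing-eq}.
\end{proof}

\section{Passing to a limit}\label{limit-sec}

We would like to apply Lemma \ref{mixing} to quadratic functions. These are unbounded, and a few remote points of $P$ could dominate their variance. We avoid this difficulty by first passing to a limiting measure, for which the error term in \eqref{mixing-eq} disappears.

\begin{definition}[Balanced measure]\label{balanced-def}
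Let $\mu$ be a Borel probability measure on $\R^d$. Let $a,p$ be independent random points with law $\mu$, and put $r:=|a-p|$. We call $\mu$ \emph{balanced} if
\begin{equation}\label{balanced-eq}
\E\big(2g(p)h(a,r)-h(a,r)^2\big)\leq\frac1k\E\big(g(p)^2\big)+\frac dk\big(\E g(p)\big)^2
\end{equation}
for all bounded continuous $g:\R^d\to\R$ and $h:\R^d\times[0,\infty)\to\R$.
\end{definition}

A point mass is balanced, so we must take care that the limit does not collapse. We must also prevent mass from escaping to infinity.

We use two standard facts about probability measures on $\R^d$ (see \cite{billingsley}). A tight sequence has a weakly convergent subsequence. If $\mu_j\to\mu$ weakly, then $\mu_j\times\mu_j\to\mu\times\mu$ weakly and $\mu(U)\leq\liminf_j\mu_j(U)$ for every open set $U$.

\begin{proposition}\label{limit}
Suppose that there are finite sets $P_j\subset\R^d$ with $|P_j|\to\infty$ and $\Delta(P_j)/|P_j|^2\to0$. Then there is a balanced measure on $\R^d$ that has finite moments of all orders and is not a point mass.
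\end{proposition}

\begin{proof}
We may assume that $|P_j|\geq2$. Choose a closed ball of least radius that contains at least nine tenths of the points of $P_j$. Its radius is positive. Similarities preserve the defect, so we may assume that it is the unit ball centred at the origin. Let $\mu_j$ be the uniform probability measure on $P_j$, and write
\[ \tau_j(R):=\mu_j\{x:|x|>R\},\qquad \eps_j:=\frac{\Delta(P_j)+|P_j|}{|P_j|^2}. \]
Thus $\eps_j\to0$, and $\tau_j(R)\leq1/10$ for $R\geq1$.

Fix $R\geq1$ and apply Lemma \ref{mixing} to $P_j$ with
\[ g(p):=\mathbf 1_{|p|>R},\qquad h(a,r):=\mathbf 1_{|a|\leq1}\mathbf 1_{r>R+1}. \]
If $h(a,|a-p|)=1$ then $g(p)=1$, so $2gh-h^2=h$. Moreover $h(a,|a-p|)=1$ whenever $|a|\leq1$ and $|p|>R+2$. Since $k\geq3$, we obtain
\[ \frac9{10}\tau_j(R+2)\leq\frac13\tau_j(R)+\tau_j(R)^2+\eps_j\leq\frac{13}{30}\tau_j(R)+\eps_j. \]
Hence $\tau_j(R+2)\leq\frac12\tau_j(R)+2\eps_j$, and by induction
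\begin{equation}\label{tails}
\limsup_{j\to\infty}\tau_j(2i+1)\leq2^{-i}\qquad(i=0,1,2,\dots).
\end{equation}

It follows that the sequence $(\mu_j)$ is tight. Let $\mu$ be the weak limit of a subsequence. By \eqref{tails} we have $\mu\{x:|x|>2i+1\}\leq2^{-i}$, so all moments of $\mu$ are finite. By the minimality of the unit ball, every open ball of radius $1/2$ has $\mu_j$-measure less than $9/10$. It therefore has $\mu$-measure at most $9/10$, so $\mu$ is not a point mass. Finally, for fixed bounded continuous $g$ and $h$, inequality \eqref{mixing-eq} for $P_j$ tends to \eqref{balanced-eq} along the subsequence. Thus $\mu$ is balanced.
\end{proof}

\section{Balanced measures and spheres}\label{sphere-sec}

In this section $\mu$ is a balanced measure on $\R^d$ that has finite fourth moment and is not a point mass. We will show that no such measure exists. The random variables $a,p,r$ are as in Definition \ref{balanced-def}, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the real space $L^2(\mu)$.

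Bounded continuous functions are dense in $L^2(\mu)$, and also in $L^2$ of the law of $(a,r)$. Both sides of \eqref{balanced-eq} are continuous in the corresponding norms. So \eqref{balanced-eq} holds for all square-integrable $g$ and $h$. In particular we may take $h$ to be the conditional expectation
\[ \Pi g:=\E\big(g(p)\mid a,r\big), \]
which gives
\begin{equation}\label{gap}
\E\big((\Pi g)^2\big)\leq\frac1k\|g\|^2\qquad\text{whenever }\int g\,d\mu=0.
\end{equation}

Let $V\subset L^2(\mu)$ be the space of functions of mean zero that have the form $\alpha|x|^2+\beta\cdot x+\gamma$. Then $\dim V\leq d+1=k$. For $b\in\R^d$, put
\[ \sigma(b):=\int|x-b|^2\,d\mu(x),\qquad f_b(x):=|x-b|^2-\sigma(b). \]
Thus $f_b\in V$, and both $\sigma(b)$ and $\|f_b\|$ depend continuously on $b$. As $\mu$ is not a point mass, $\sigma(b)>0$ for all $b$. If $b\in\supp\mu$, then $\|f_b\|>0$, because $f_b$ is continuous and $f_b(b)=-\sigma(b)\neq0$.

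Since $a\in\supp\mu$ almost surely, for $g\in V$ we may define the random variable
\begin{equation}\label{L-def}
Lg:=\frac{\langle g,f_a\rangle}{\|f_a\|^2}f_a(p)=\frac{\langle g,f_a\rangle}{\|f_a\|^2}\big(r^2-\sigma(a)\big).
\end{equation}
It is a function of $(a,r)$. For fixed $a$, it is the best approximation to $g(p)$ by a linear function of $r^2$.

\begin{lemma}[Shell averages are linear]\label{trace}
We have $\dim V=k$, and $\Pi g=Lg$ almost surely for every $g\in V$.
\end{lemma}

\begin{proof}
Let $g\in V$. Integrating first over $p$, we find that
\[ \E\big((Lg)^2\big)=\E\frac{\langle g,f_a\rangle^2}{\|f_a\|^2}=\E\big(g(p)\,Lg\big). \]
The middle expression is at most $\|g\|^2$, so $Lg$ is square-integrable. Since $Lg$ is a function of $(a,r)$, the last expression equals $\E(\Pi g\cdot Lg)$. Therefore
\[ \E\big((\Pi g)^2\big)=\E\frac{\langle g,f_a\rangle^2}{\|f_a\|^2}+\E\big((\Pi g-Lg)^2\big). \]
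Sum this over an orthonormal basis $g_1,\dots,g_s$ of $V$. As $f_a\in V$, we have $\sum_i\langle g_i,f_a\rangle^2=\|f_a\|^2$. So \eqref{gap} yields
\[ 1+\sum_{i=1}^s\E\big((\Pi g_i-Lg_i)^2\big)\leq\frac sk\leq1. \]
Hence $s=k$ and $\Pi g_i=Lg_i$ almost surely for each $i$. The lemma follows by linearity.
\end{proof}

We now use this linearity to place the whole of $\mu$ on a sphere.

\begin{proposition}\label{on-sphere}
There is an affine function $\ell$ on $\R^d$ such that $|x|^2=\ell(x)$ for $\mu$-almost every $x$.
\end{proposition}

\begin{proof}
Choose an affine function $\ell$ that represents the orthogonal projection of $|x|^2$ onto the affine functions in $L^2(\mu)$. Put
\[ g(x):=|x|^2-\ell(x). \]
The zero set of $g$ is the sphere of best fit to $\mu$. The function $g$ is orthogonal to every affine function, so it has mean zero and lies in $V$. Suppose for a contradiction that $\|g\|>0$.

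For every $b$ the function $f_b-g$ is affine, so $\langle g,f_b\rangle=\|g\|^2$. Lemma \ref{trace} and \eqref{L-def} now give
\begin{equation}\label{regression}
\E\big(g(p)\mid a,r\big)=\frac{\|g\|^2}{\|f_a\|^2}\big(r^2-\sigma(a)\big)\qquad\text{almost surely.}
\end{equation}

Since $g$ has mean zero, there is a point $b\in\supp\mu$ with $g(b)\geq0$. For $\rho>0$, let $U_\rho$ be the event that $|a-b|<\rho$ and $r<\rho$. This event is determined by $(a,r)$. It has positive probability, because it occurs whenever $a$ and $p$ both lie in the open ball of radius $\rho/2$ about $b$. Averaging \eqref{regression} over $U_\rho$, we obtain
\[ \E\big(g(p)\mid U_\rho\big)=\E\Big(\frac{\|g\|^2}{\|f_a\|^2}\big(r^2-\sigma(a)\big)\Bigm|U_\rho\Big). \]
On $U_\rho$ both $a$ and $p$ are within $2\rho$ of $b$. Let $\rho\to0$. By continuity, and since $\|f_b\|>0$, we conclude that
\[ g(b)=-\frac{\|g\|^2\sigma(b)}{\|f_b\|^2}<0. \]
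This contradicts the choice of $b$. Hence $g=0$ in $L^2(\mu)$.
\end{proof}

\emph{Proof of Theorem \ref{stability}.} If the theorem fails, then there are finite sets $P_j\subset\R^d$ with $|P_j|\to\infty$ and $\Delta(P_j)/|P_j|^2\to0$. Proposition \ref{limit} provides a measure $\mu$ of the kind considered in this section. By Proposition \ref{on-sphere}, the space $V$ is spanned by the $d$ coordinate functions with their means subtracted. Thus $\dim V\leq d<k$, contrary to Lemma \ref{trace}.\qed

\section{The Erd\H{o}s--Pach problem}\label{final-sec}

\emph{Proof of Theorems \ref{main}, \ref{main-circles} and \ref{main-d}.} Let $P$ be a set of $n$ points in $\R^d$ that satisfies either hypothesis of Proposition \ref{small-defect}. Let $\delta$ and $n_1$ be as in Theorem \ref{stability}. For $n\geq n_1$ these two results give
\[ \frac1n\sum_{a\in P}D(a)\geq\frac{n-1}{k}+\frac{\delta n}{k^2(k+1)}. \]
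Put $c_d:=\delta/(2k^2(k+1))$. The right-hand side is at least $(\frac1k+c_d)n$ as soon as $n\geq1/(kc_d)$. This proves Theorem \ref{main-d}. Taking $d=2$, it proves Theorem \ref{main} and the first assertion of Theorem \ref{main-circles}.

For the second assertion, suppose that two distinct pairs $\{p,q\}$ and $\{p',q'\}$ in the plane have the same perpendicular bisector $\lambda$. Reflection in $\lambda$ interchanges the points of each pair, so the pairs are disjoint. If $p,q,p'$ are collinear, then their line is preserved by the reflection and so contains $q'$. Otherwise the circle through $p,q,p'$ has its centre on $\lambda$, and it too contains $q'$. In either case $P$ has four points on a line or on a circle.\qed\vspace{11pt}

\emph{Remarks.} Since $D(a)\leq n$ for every $a$, Theorem \ref{main} implies that at least $cn/2$ points of $P$ each determine at least $(\frac13+\frac c2)n$ distances.

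We do not know whether the analogue of Theorem \ref{main} holds for points on $S^2$ with no three on a great circle. The last example of Section \ref{examples-sec} shows that the mixing inequality alone cannot decide this.

\end{document}
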